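\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\PV}{P.V.}

\begin{document}

\title[Global continuation of nonlocal Delaunay hypersurfaces]{Global continuation and pinch-off of Delaunay hypersurfaces with constant nonlocal mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{Keywords: Nonlocal mean curvature; Delaunay hypersurfaces; Global bifurcation; Conical singularities.}

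\begin{abstract}
We study periodic hypersurfaces of revolution with constant nonlocal mean curvature, in all dimensions $N\ge2$ and for all orders $\a\in(0,1)$. We prove that the local branch bifurcating from the straight cylinder continues globally until its necks close, and that every limiting configuration has double cone singularities of a universal aperture. We then extend the family through the change of topology, to a continuum of disconnected solutions which approach a chain of infinitely distant balls. The proofs combine the Fredholm property of the linearized operator at an arbitrary profile with scale invariant a priori estimates.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the global structure of the family of periodic hypersurfaces of revolution with constant nonlocal mean curvature. Let $N\ge2$ and $\a\in(0,1)$. If the boundary of $E\subset\R^N$ is of class $C^{1+\b}$ near $X\in\partial E$ for some $\b>\a$, its nonlocal mean curvature at $X$ is
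\[
H_E(X):=\PV\int_{\R^N}\frac{\chi_{E^c}(Y)-\chi_E(Y)}{|X-Y|^{N+\a}}\,dY .
\]
This is the first variation of the fractional perimeter of \cite{CRS}. We consider sets of the form
\[
E_u:=\{(t,z)\in\R\times\R^{N-1}:\ |z|<u(t)\}.
\]
The cylinder of radius $R$ has curvature $bR^{-\a}$, where $b=b(N,\a)>0$. We use the scaling of the problem to normalize the equation to
\begin{equation}\label{eq:main}
H_{E_u}=b .
\end{equation}

For the classical mean curvature, the embedded Delaunay hypersurfaces in $\R^N$, $N\ge3$, form a curve which joins the cylinder to a chain of tangent spheres. This is read off from an ordinary differential equation, which has no counterpart for \eqref{eq:main}. In the nonlocal case, two perturbative families are known. Cabr\'e, Fall, Sol\`a-Morales and Weth \cite{CFSW} for $N=2$, and Cabr\'e, Fall and Weth \cite{CFW1} in general, constructed a local branch bifurcating from the cylinder. In \cite{CFW2}, the latter authors found periodic arrays of nearly spherical components at large mutual distance. Periodic solutions of prescribed volume were obtained variationally by D\'avila, del Pino, Dipierro and Valdinoci \cite{DDDV} and by Cabr\'e, Csat\'o and Mas \cite{CCM}, but minimization does not produce a connected family.

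The problem of continuing the local branch globally and of identifying its limiting configurations was raised in \cite{CFW1,CFW2}. The classical answer cannot carry over, since a chain of tangent balls does not have constant nonlocal mean curvature. To our knowledge the problem has remained open in every dimension, and we solve it here.

By a \emph{solution} we mean a pair $(L,u)$ with the following properties: $L>0$; the function $u\ge0$ is continuous, even, $2L$-periodic and nonincreasing on $[0,L]$; $u(0)>0$; $u$ is smooth on $\{u>0\}$; and \eqref{eq:main} holds at all boundary points off the axis $\{z=0\}$. We regard $(L,u)$ as the point $(L,u(L\,\cdot))$ of $\R\times C([0,1])$. The local branch starts at $p_*:=(L_*,1)$, with $L_*$ as in Lemma \ref{lem:cyl} below.

By \cite[Theorem 3]{DDW}, there is exactly one $\kappa_*=\kappa_*(N,\a)>0$ for which the double cone $\{|z|<\kappa_*|t|\}$ has zero nonlocal mean curvature. For $N=2$, symmetry gives $\kappa_*=1$. We call a solution \emph{conical} if
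\[
u>0\ \text{ on }(-L,L),\qquad u(L)=0,\qquad \lim_{t\to L^-}u'(t)=-\kappa_* .
\]

We begin with the branch of smooth, connected hypersurfaces.

\begin{theorem}\label{th:1}
Let $N\ge2$ and $\a\in(0,1)$. There exist a pathwise connected set $\cC$ of solutions, containing $p_*$ and the local branch, and a constant $C=C(N,\a)$ with the following properties.
\begin{enumerate}
\item[(i)] If $(L,u)\in\cC\setminus\{p_*\}$, then $u$ is smooth and positive, and $u'<0$ on $(0,L)$. Moreover $1/C\le L\le C$ and $1\le\max u\le C$.
\item[(ii)] The neck size $\min u$ takes every value in $(0,1]$ on $\cC$.
\item[(iii)] Every sequence in $\cC$ whose neck sizes tend to zero has a subsequence which converges to a conical solution.
\end{enumerate}
\end{theorem}

The family does not stop when the necks close.

\begin{theorem}\label{th:2}
Let $N\ge2$ and $\a\in(0,1)$. There is a closed connected set $\cD\supset\cC$ of solutions on which $L$ is unbounded. Each $(L,u)\in\cD$ is of exactly one of the following types.
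\begin{enumerate}
\item[(I)] $u>0$ on $\R$, so that $E_u$ is smooth and connected.
\item[(II)] For some $T<L$, we have $u>0$ on $[0,T)$ and $u=0$ on $[T,L]$. The boundary of $E_u$ is smooth, also on the axis.
\item[(III)] $(L,u)$ is conical.
\end{enumerate}
All three types occur, and types {\rm(I)} and {\rm(II)} form relatively open subsets of $\cD$. All elements with $L$ large are of type {\rm(II)}. As $L\to\infty$ in $\cD$,
\[
\sup_{0\le t\le L}\Big|u(t)-\sqrt{(R_*^2-t^2)_+}\Big|\to0,
\]
where $R_*$ is the radius of the ball with nonlocal mean curvature $b$.
\end{theorem}

Thus the cylinder is linked to widely separated, almost round components, and every connected subset of $\cD$ which realizes such a link contains a conical solution. This resembles the merger transition proposed by Kol \cite{Kol} for black strings. We do not claim that $\cD$ is a single curve, or that the conical solution is unique.

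Our starting point is the method of Attiogbe, Fall and Weth \cite{AFW} for the nonlocal mean curvature flow of graphs; see also \cite{MW} for periodic graphs. They resolve the kernel of the linearization at an \emph{arbitrary} graph in polar coordinates, freeze it at the singularity, and show that the remainder has lower order in H\"older spaces. In \cite{AFW} this yields an analytic semigroup. For hypersurfaces of revolution, the frozen operator is a positive function times a one-dimensional fractional Laplacian. The same splitting therefore shows that the linearization is Fredholm of index zero at every positive profile, and degree theory becomes available. The local theory of \cite{CFSW,CFW1} needs the linearization only at the cylinder, as does the recent bifurcation analysis of shrinking spheres \cite{CN} only at the sphere.

Two more ingredients are needed. First, the radial component of the normal is a positive supersolution of a Jacobi equation. The resulting stability inequality controls the normal of the profile curve in $H^{(1+\a)/2}\subset C^{\a/2}$, on the scale of the distance to the axis. Related uses of the Jacobi operator and of stability appear in \cite{CC,CCS,CSV}. Second, to cross the change of topology we add a repulsive term which prevents the neck from closing, in the manner of the disjoining pressure of thin film theory. Our estimates do not depend on this term, and we remove it at the end.

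Section \ref{s:2} contains kernel estimates and the results we quote. In Section \ref{s:3} we study the curvature operator and construct global branches of the regularized problem. Section \ref{s:4} provides the a priori estimates, and both theorems are proved in Section \ref{s:5}.

\section{Notation and preliminary estimates}\label{s:2}

We fix $\b\in(\a,1)$. Constants $c,C>0$ depend only on $N,\a,\b$, unless the context indicates otherwise. Let $S:=S^{N-2}$, with the counting measure if $N=2$, and fix $e\in S$. We write $H(u)(t):=H_{E_u}(t,u(t)e)$.

For points $P=(t,r)$ and $Q=(\tau,\rho)$ of the half plane $\Pi:=\R\times(0,\infty)$, we put $d:=|P-Q|$ and
\[
K_j(P,Q):=\int_S\frac{(\omega\cdot e)^j\,d\omega}{(d^2+r\rho|\omega-e|^2)^{\frac{N+\a}2}},\qquad j=0,1 .
\]
The bracket in the denominator is the squared distance between $(t,re)$ and $(\tau,\rho\omega)$.

\subsection{Estimates in polar coordinates}

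The following is a one-dimensional variant of the estimates in \cite[Section 2.1]{AFW}.

\begin{lemma}\label{lem:polar}
Let $B_y,q_y$ be functions on $\R$, depending measurably on $y\in\R$, with $|B_y|\le\min(|y|,1)^\b$, $[B_y]_{C^\b}\le1$ and $\|q_y\|_{C^{\b-\a}}\le1$. Then
\[
\Big\|\int_\R q_yB_y\,|y|^{-1-\a}\,dy\Big\|_{C^{\b-\a}}\le C .
\]
\end{lemma}

\begin{proof}
The supremum bound is clear. Between two points at distance $h\le1$, the function $q_yB_y$ changes by at most
$h^{\b-\a}\min(|y|,1)^\b+2\min(|y|,h)^\b$. The integral of this against $|y|^{-1-\a}$ is at most $Ch^{\b-\a}$.
\end{proof}

\begin{lemma}\label{lem:kernel}
{\rm(i)} There is a positive $g\in C^1([0,\infty))$, with $g$ and $(1+\xi)g'(\xi)$ bounded, such that
\[
K_0=(r\rho)^{-\frac{N-2}2}\,d^{-2-\a}\,g\big(d/\sqrt{r\rho}\big).
\]
{\rm(ii)} We have $0<K_1<K_0$ and
\[
\rho^{N-2}K_0\le Cd^{-2-\a},\qquad \rho^{N-2}(K_0-K_1)\le Cd^{-\a}(r+d)^{-2}.
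\]
If $d\le r/2$, then $\rho^{N-2}K_1\ge c\,d^{-2-\a}$.

{\rm(iii)} If $t,\tau\in(0,L)$ and $t\neq\tau$, then
\[
\sum_{j\in\mathbb Z}\Big[K_0\big(P,(\tau+2jL,\rho)\big)-K_0\big(P,(-\tau+2jL,\rho)\big)\Big]>0 .
\]
\end{lemma}

\begin{proof}
(i) Take $g(\xi)=\xi^{2+\a}\int_S(\xi^2+|\omega-e|^2)^{-(N+\a)/2}d\omega$. The claims are clear for $N=2$, and for $\xi\ge1$. For $N\ge3$, the variable $\theta=|\omega-e|\in[0,2]$ has density $c\,\theta^{N-3}(1-\theta^2/4)^{(N-4)/2}$. Split the integral with a smooth cutoff near $\theta=0$. The outer part is $\xi^{2+\a}$ times a smooth function. After the substitution $\theta=\xi\zeta$, the inner part becomes
\[
\int_0^\infty\zeta^{N-3}(1+\zeta^2)^{-\frac{N+\a}2}\chi(\xi\zeta)\,d\zeta ,
\]
with $\chi$ smooth, compactly supported and positive at $0$. This is $C^1$ up to $\xi=0$ and positive there.

(ii) The denominator decreases in $\omega\cdot e$, so $K_1>0$. If $d\ge r/2$, then $\rho\le3d$ and $K_0\le Cd^{-N-\a}$, which gives both upper bounds. If $d\le r/2$, then $\rho$ is comparable to $r$ and $\xi:=d/\sqrt{r\rho}<1$. The upper bounds follow from (i), from $1-\omega\cdot e=\frac12|\omega-e|^2$, and from
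\[
\int_S|\omega-e|^2(\xi^2+|\omega-e|^2)^{-\frac{N+\a}2}d\omega\le C\xi^{-\a}.
\]
Finally, $K_1/K_0$ is a positive continuous function of $\xi$ which tends to $1$ as $\xi\to0$. Together with (i), this gives the lower bound.

(iii) We argue as in \cite{CCM}. For fixed $r,\rho$, the kernel $K_0$ is a superposition of the Gaussians $e^{-\lambda(t-\tau)^2}$ with a positive measure. For each Gaussian, the sum is a positive multiple of the Dirichlet heat kernel of $(0,L)$.
\end{proof}

Let $E$ be a set of revolution with profile curve $\g\subset\Pi$. We denote by $\ell$ the arc length, by $\nu=(\nu_1,\nu_2)$ the outer normal in the $(t,r)$-plane, and we set $d\mu:=r^{N-2}d\ell$. By the divergence theorem, the derivative of $H_E$ in a tangent direction $\mathbf t$ equals
$2\,\PV\int_{\partial E}\mathbf t\cdot\nu_E(Y)\,|X-Y|^{-N-\a}d\sigma(Y)$; see \cite{CFSW,CFMN}. In the direction $(\nu_2,-\nu_1)$ this reads
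\begin{equation}\label{eq:J}
\partial_\ell H_E(P)=2\,\PV\int_\g\big[\nu_2(P)\nu_1(Q)K_0-\nu_1(P)\nu_2(Q)K_1\big]\,d\mu(Q).
\end{equation}
We use \eqref{eq:J} only when $\g$ is smooth and its length in discs grows at most linearly with the radius. The integral then converges at infinity by Lemma \ref{lem:kernel}(ii).

\subsection{Results from the literature}\label{ss:known}

\textbf{(R) Regularity} \cite[Theorem 1.1]{Fall}. Suppose that, near a boundary point, $E$ is the subgraph of a Lipschitz function $\phi$, and that $H_E=\Phi$ holds there weakly, with $\Phi$ a smooth function on $\R^N$. Then $\phi$ is smooth. Its interior $C^k$ norms are bounded in terms of $k$, the Lipschitz constant, the size of the neighborhood and finitely many derivatives of $\Phi$.

The result in \cite{Fall} is stated for global subgraphs. Replacing $E$ by one changes $H_E$ locally by a smooth function of the point, with universal bounds, and one bootstraps with the right hand side evaluated at $(x,\phi(x))$. For a global subgraph, the weak meaning of $H_E$ is the distribution
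\begin{equation}\label{eq:weak}
\varphi\mapsto\iint_{\R^{N-1}\times\R^{N-1}}\mathcal G\Big(\frac{\phi(x)-\phi(y)}{|x-y|}\Big)\frac{\varphi(x)-\varphi(y)}{|x-y|^{N-1+\a}}\,dx\,dy ,
\end{equation}
where $\mathcal G(p)=\int_0^p(1+s^2)^{-(N+\a)/2}ds$ is bounded.

\textbf{(M) Tangent cones} \cite[Section 6]{MSW}. Suppose that $E$ has finite $\a$-perimeter in a ball around $X_0$, and that the first variation of the $\a$-perimeter along every smooth vector field $\Xi$ supported in that ball equals $b\int_E\operatorname{div}\Xi$. Then every $L^1_{loc}$ limit of $(E-X_0)/\lambda_j$, with $\lambda_j\to0$, is a cone. This is a consequence of the monotonicity formula.

\textbf{(A) Alexandrov theorem} \cite{CFSW,CFMN}. A nonempty, bounded, smooth open set with constant nonlocal mean curvature is a ball.

\textbf{(B) Global bifurcation} \cite[Theorem 4.3]{SW}. Let $\mathcal X,\mathcal Y$ be Banach spaces and let $V\subset\R\times\mathcal X$ be open and connected. Let $F:V\to\mathcal Y$ be smooth, with $F(L,v_0)=0$ for all $L$ and with $D_vF$ Fredholm of index zero throughout $V$. Assume that the kernel of $D_vF(L_*,v_0)$ is spanned by a single vector $w\ne0$, and that $\partial_LD_vF(L_*,v_0)w$ is not in the range. Then the zeros with $v\neq v_0$ near $(L_*,v_0)$ lie on a single curve through this point. Moreover, the component of $(L_*,v_0)$ in the closure of the set of all zeros with $v\ne v_0$ is either not compact in $V$, or contains a point $(L,v_0)$ with $L\ne L_*$.

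\section{The nonlocal mean curvature operator and a regularized problem}\label{s:3}

Let $\mathcal X\subset C^{1+\b}(\R)$ and $\mathcal Y\subset C^{\b-\a}(\R)$ be the subspaces of even, $2$-periodic functions, and let
\[
V:=\{(L,v)\in\R\times\mathcal X:\ L>0,\ \min v>0\}.
\]
We identify $(L,v)$ with $(L,u)$, where $u=v(\cdot/L)$, and put $\cH(L,v)(x):=H(u)(Lx)$.

\subsection{Regularity and linearization}

\begin{proposition}\label{prop:op}
The map $\cH:V\to\mathcal Y$ is real analytic, and $D_v\cH$ is Fredholm of index zero at every point of $V$. In the variable $t$,
\begin{equation}\label{eq:DH}
DH(u)\varphi(t)=2\,\PV\int_\R\big[\varphi(t)K_1-\varphi(\tau)K_0\big]u(\tau)^{N-2}\,d\tau ,
\end{equation}
where the kernels are evaluated at $P=(t,u(t))$ and $Q=(\tau,u(\tau))$.
\end{proposition}

\begin{proof}
We compare $E_u$ with the cylinder through the base point:
\[
\cH(L,v)(x)=\frac b{v(x)^{\a}}-2L\,\PV\!\int_\R\!\int_S\!\int_{v(x)}^{v(x+y)}\!\!\!\frac{\rho^{N-2}\,d\rho\,d\omega\,dy}{\big(L^2y^2+(\rho-v(x))^2+\rho v(x)|\omega-e|^2\big)^{\frac{N+\a}2}} .
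\]
Put $\varrho^2:=y^2+|\omega-e|^2$, $\vartheta:=y^2/\varrho^2$ and $p_y(x):=\int_0^1v'(x+\lambda y)\,d\lambda$. The innermost integral equals $y\varrho^{-N-\a}\Psi_\vartheta(L,v(x),v(x+y),p_y(x))$, where
\[
\Psi_\vartheta(L,a,\tilde a,p):=p\int_0^1\frac{a_\lambda^{N-2}\,d\lambda}{\big(\vartheta(L^2+\lambda^2p^2)+(1-\vartheta)a\,a_\lambda\big)^{\frac{N+\a}2}},\qquad a_\lambda:=(1-\lambda)a+\lambda\tilde a .
\]
Pairing $y$ with $-y$, we obtain
\[
\cH(L,v)=bv^{-\a}-2L\int_0^\infty\!\!\int_Sy\varrho^{-N-\a}B_{y,\omega}\,d\omega\,dy ,
\]
\[
B_{y,\omega}:=\Psi_\vartheta(L,v,v(\cdot+y),p_y)-\Psi_\vartheta(L,v,v(\cdot-y),p_{-y}).
\]
Uniformly in $\vartheta\in[0,1]$, the function $\Psi_\vartheta$ is holomorphic and bounded on a complex neighborhood of any compact subset of $\{L,a,\tilde a>0,\ p\in\R\}$. Hence, for $(L,v)$ in a complex neighborhood of a given point of $V$, we have $|B_{y,\omega}|\le C\min(y,1)^\b$ and $[B_{y,\omega}]_{C^\b}\le C$. Since $\int_Sy\varrho^{-N-\a}d\omega\le Cy^{-1-\a}$, Lemma \ref{lem:polar} shows that $\cH$ is bounded in $C^{\b-\a}$ on this neighborhood. Its point values are holomorphic. Therefore $\cH$ is holomorphic.

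To obtain \eqref{eq:DH}, replace the kernel by a smooth radial one which agrees with it outside $B_\delta$. The motion of the boundary then contributes the term with $\varphi(\tau)$. By the divergence theorem, the motion of the base point contributes the term with $\varphi(t)$. As $\delta\to0$, the errors in $H$ and in \eqref{eq:DH} are $O(\delta^{\b-\a})$, locally uniformly in $u$, because the leading odd terms cancel.

We now freeze the kernel, following \cite[Section 3.2]{AFW}. Write \eqref{eq:DH} as
\[
DH(u)\varphi(t)=2\,\PV\int_\R\big(\varphi(t)-\varphi(t+y)\big)\frac{A(t,y)}{|y|^{2+\a}}\,dy+\varphi(t)\,\big(DH(u)1\big)(t).
\]
By Lemma \ref{lem:kernel}(i), with $p=\int_0^1u'(t+\lambda y)\,d\lambda$,
\[
A(t,y)=\Big(\frac{u(t+y)}{u(t)}\Big)^{\frac{N-2}2}(1+p^2)^{-\frac{2+\a}2}\,g\bigg(\frac{|y|\sqrt{1+p^2}}{\sqrt{u(t)u(t+y)}}\bigg).
\]
Thus $A(\cdot,0)>0$, $\|A(\cdot,y)\|_{C^\b}\le C$ and $|A(t,y)-A(t,0)|\le C\min(|y|,1)^\b$. Apply Lemma \ref{lem:polar} with $B_y=A(\cdot,y)-A(\cdot,0)$ and $q_y=(\varphi-\varphi(\cdot+y))/|y|$. It gives
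\[
DH(u)=c_\a A(\cdot,0)\big((-\Delta)^{\frac{1+\a}2}+1\big)+\mathcal R,\qquad \|\mathcal R\varphi\|_{C^{\b-\a}}\le C\|\varphi\|_{C^{1+\b-\a}},
\]
with $c_\a>0$. On even periodic functions, the first term is an isomorphism from $C^{1+\b}$ to $C^{\b-\a}$, and $\mathcal R$ is compact.
\end{proof}

The next computation is essentially contained in \cite{CFSW,CFW1}.

\begin{lemma}\label{lem:cyl}
At $u\equiv R$, the operator \eqref{eq:DH} is the Fourier multiplier $R^{-1-\a}\Lambda(R\xi)$. The function $\Lambda$ is even and continuous, $\Lambda(0)=-\a b$, $\Lambda'>0$ on $(0,\infty)$, and $\Lambda(\xi)\to\infty$ as $\xi\to\infty$. In particular, there is a unique $L_*>0$ with $\Lambda(\pi/L_*)=0$.
\end{lemma}

\begin{proof}
By scaling we may take $R=1$. Then
\[
\Lambda(\xi)=2\int_\R(1-\cos\xi y)K_0\big((0,1),(y,1)\big)\,dy-\a b .
\]
The kernel is a positive superposition of Gaussians and has infinite integral. The claims follow from
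$\int_\R(1-\cos\xi y)e^{-\lambda y^2}dy=\sqrt{\pi/\lambda}\,(1-e^{-\xi^2/(4\lambda)})$.
\end{proof}

\subsection{Global branches of the regularized problem}

Fix a smooth nonincreasing function $G$ on $(0,\infty)$ with $G=0$ on $[1,\infty)$ and $G(s)\ge bs^{-\a}$ on $(0,1/2]$. For $0<\e\le1/4$ put
\[
f_\e(r):=b+\e^{-\a}G(r/\e),\qquad\text{and let } f_0:\equiv b .
\]
For $\e\in[0,1/4]$ we consider the equation
\begin{equation}\label{eq:reg}
H(u)=f_\e(u),\qquad(L,u)\in V .
\end{equation}
Its solutions are smooth by (R). For $(L,u)\in V$ and odd $2L$-periodic $\varphi\in H^{(1+\a)/2}_{loc}(\R)$, let
\[
\cQ(\varphi):=\int_{-L}^L\!\int_\R(\varphi(t)-\varphi(\tau))^2\big(u(t)u(\tau)\big)^{N-2}K_0\,d\tau\,dt+\int_{-L}^L\big(DH(u)1-f_\e'(u)\big)\varphi^2u^{N-2}dt .
\]
This is the quadratic form of $DH(u)-f_\e'(u)$ in $L^2(u^{N-2}dt)$. Let $\mu_1\le\mu_2\le\dots$ be its eigenvalues on odd functions.

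A small change of $(L,u)$ in $V$ changes the kernel, in the variable $t/L$, by a factor uniformly close to $1$. It changes the potential by a uniformly small amount. By the min-max principle, each $\mu_k$ is continuous on $V$.

\begin{proposition}\label{prop:branch}
For each $\e\in[0,1/4]$ there is a closed, connected, noncompact subset $\cC_\e$ of $V$ which contains $p_*$ and consists of solutions of \eqref{eq:reg}. Its elements satisfy
\[
\max u\ge1,\qquad\min u>\e/2,\qquad\mu_1=0 .
\]
Except at $p_*$, they also satisfy $u'<0$ on $(0,L)$. The set $\cC_0$ is pathwise connected.
\end{proposition}

\begin{proof}
We apply (B) to $F=\cH(L,v)-f_\e(v)$ with $v_0\equiv1$. The Fredholm property is Proposition \ref{prop:op}. By Lemma \ref{lem:cyl}, $D_vF(L,1)$ multiplies $\cos k\pi x$ by $\Lambda(k\pi/L)$. So the kernel at $L_*$ is spanned by $\cos\pi x$, and transversality follows from $\Lambda'>0$. Let $\cC'$ be the component given by (B).

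Let $m$ and $M$ be the minimum and maximum of a solution of \eqref{eq:reg}. Comparison with the inscribed and circumscribed cylinders gives
\[
f_\e(m)\le bm^{-\a},\qquad f_\e(M)\ge bM^{-\a}.
\]
The first inequality implies $m>\e/2$. The second implies $M\ge1$ or $M<\e$. By connectedness, $M\ge1$ on $\cC'$. In particular, the only constant function occurring in $\cC'$ is $1$.

Next we show that $\mu_1$ is simple. Given an odd $\varphi$, let $\tilde\varphi$ be the odd periodic function which equals $|\varphi|$ on $(0,L)$. Then
\[
\cQ(\varphi)-\cQ(\tilde\varphi)=4\iint_{(0,L)^2}\big(|\varphi(t)\varphi(\tau)|-\varphi(t)\varphi(\tau)\big)k(t,\tau)\,dt\,d\tau ,
\]
where $k>0$ is $(u(t)u(\tau))^{N-2}$ times the sum in Lemma \ref{lem:kernel}(iii). Hence no first eigenfunction changes sign on $(0,L)$, and $\mu_1<\mu_2$.

If $u$ is a nonconstant solution, then $u'$ is an odd eigenfunction with eigenvalue $0$. By continuity, $0$ is an eigenvalue at every point of $\cC'$. The set $\{\mu_1=0\}$ is therefore closed in $\cC'$, and also open, because $\mu_2>0$ near it. It contains $p_*$, so $\mu_1=0$ on all of $\cC'$. At $(L,1)$ we have $\mu_1=\Lambda(\pi/L)$. Thus $p_*$ is the only trivial point of $\cC'$, and (B) shows that $\cC'$ is not compact.

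At all other points of $\cC'$, the function $u'$ is a first eigenfunction, so it does not change sign on $(0,L)$. If $u'(t)=0$ for some $t\in(0,L)$, the linearized equation gives $\int_0^Lu'(\tau)k(t,\tau)\,d\tau=0$, which is impossible.

Let $\cC_\e$ be the part of $\cC'$ where $u'\le0$ on $(0,L)$. Then $\cC'$ is the union of the closed set $\cC_\e$ and its image under the shift by half a period. These two sets meet only at $p_*$. So $\cC_\e$ is connected and noncompact.

Finally, for $\e=0$ the map $F$ is analytic. By the Lyapunov--Schmidt reduction, near any point other than $p_*$ its zero set is homeomorphic to a finite-dimensional real analytic set. Such sets are locally pathwise connected. Near $p_*$, the set $\cC_0$ is an arc. Being connected and locally pathwise connected, $\cC_0$ is pathwise connected.
\end{proof}

\section{A priori estimates}\label{s:4}

\subsection{Scale invariant regularity}

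Let $(L,u)\in\cC_\e$ and let $\g$ be the graph of $u$. Put
\[
M:=\max u,\qquad m:=\min u,\qquad O:=M-m,\qquad\Theta:=1+O/L .
\]
A disc of radius $s$ meets at most $2s/L+2$ monotone arcs of $\g$. Each of them has vertical extent at most $\min(2s,O)$ in the disc. Hence
\begin{equation}\label{eq:length}
\ell(\g\cap B_s(P))\le C\Theta s\qquad\text{for all $P$ and all $s>0$.}
\end{equation}

\begin{lemma}\label{lem:energy}
Let $P_0=(t_0,r_0)\in\g$ and $0<s\le r_0/8$. Then
\[
\iint_{(\g\cap B_s(P_0))^2}\frac{|\nu(P)-\nu(Q)|^2}{|P-Q|^{2+\a}}\,d\ell(P)\,d\ell(Q)\le C\Theta^2s^{-\a}.
\]
\end{lemma}

\begin{proof}
Define
\[
W(P):=\int_\g\Big[\tfrac12|\nu(P)-\nu(Q)|^2K_1-\nu_1(P)\nu_1(Q)(K_0-K_1)\Big]d\mu(Q).
\]
By \eqref{eq:reg}, we have $\partial_\ell H=-f_\e'(r)\nu_1$. Multiply \eqref{eq:J} by $-\nu_1(P)/2$ and use $|\nu|=1$. This gives
\[
\PV\int_\g\big(\nu_2(Q)-\nu_2(P)\big)K_1\,d\mu(Q)+W(P)\nu_2(P)=\tfrac12f_\e'(r)\nu_1(P)^2\le0 .
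\]
Note that $\nu_2>0$. Let $\eta$ be a Lipschitz function with compact support. We multiply by $\eta^2/\nu_2$, integrate and symmetrize. The elementary inequality
\[
(a-\tilde a)\Big(\frac{\eta^2}a-\frac{\tilde\eta^2}{\tilde a}\Big)\le(\eta-\tilde\eta)^2\qquad(a,\tilde a>0)
\]
then yields
\begin{equation}\label{eq:stab}
\int_\g W\eta^2\,d\mu\le\frac12\iint_{\g\times\g}(\eta(P)-\eta(Q))^2K_1\,d\mu(P)\,d\mu(Q).
\end{equation}
Choose $0\le\eta\le1$ equal to $1$ on $B_s(P_0)$, supported in $B_{2s}(P_0)$, with Lipschitz constant $1/s$. We use Lemma \ref{lem:kernel}(ii) and \eqref{eq:length} on dyadic annuli. For $P\in\g\cap B_{2s}(P_0)$ they give
\[
\int_\g\min(d/s,1)^2K_1\,d\mu(Q)\le C\Theta s^{-1-\a},\qquad\int_\g(K_0-K_1)\,d\mu(Q)\le C\Theta r_0^{-1-\a}.
\]
Also $\mu(\g\cap B_{2s}(P_0))\le C\Theta s\,r_0^{N-2}$. Insert these bounds in \eqref{eq:stab}, use the lower bound on $K_1$ from Lemma \ref{lem:kernel}(ii), and divide by $r_0^{N-2}$.
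\end{proof}

Let $E$ be a set of revolution generated by an open set $A\subset\Pi$, with profile $\g=\partial A\cap\Pi$. We call $E$ \emph{tame}, with constants $c_0\le1/4$ and $C_1,C_2,\dots$, if the following conditions hold.
\begin{enumerate}
\item[(T1)] $\ell(\g\cap B_s(P))\le C_1s$ for all discs $B_s(P)$.
\item[(T2)] For each $P=(t,r)\in\g$, there are orthonormal coordinates centered at $P$ in which $A\cap(-c_0r,c_0r)^2$ is the subgraph of a function $\phi$ with $\phi(0)=\phi'(0)=0$, $|\phi'|\le1/2$ and $|\phi^{(k)}|\le C_kr^{1-k}$ for all $k\ge2$.
\end{enumerate}
These conditions are invariant under dilations and under translations along the axis. By the Arzel\`a--Ascoli theorem, a sequence of uniformly tame sets has a subsequence converging in $L^1_{loc}$ to a tame set. The profiles converge smoothly and with multiplicity one in $\Pi$. The curvatures at corresponding points off the axis converge as well, by smooth convergence near the point and dominated convergence away from it.

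\begin{proposition}\label{prop:tame}
For $\e\in[0,1/4]$ and $(L,u)\in\cC_\e$, we have $L\ge c$ and $\max u\le C$, and $E_u$ is tame. All constants depend only on $N$ and $\a$.
\end{proposition}

\begin{proof}
We may assume that $u$ is not constant.

\emph{Step 1: $O\le CL$.} Suppose that $O/L$ is large, and apply Lemma \ref{lem:energy} with $P_0=(0,M)$ and $s=O/8$. The disc $B_s(P_0)$ contains at least $c(O/L)^2$ of the cells
\[
[(2j-1)L,(2j+1)L]\times[M-(i+1)L,M-iL],\qquad j\in\mathbb Z,\ i\ge0 .
\]
Each cell contains a descending arc of $\g$ and its mirror image. The two arcs have the same length, and the integrals of $\nu_1$ over them are $L$ and $-L$. By the Cauchy--Schwarz inequality, the integral of $|\nu(P)-\nu(Q)|^2$ over their product is at least $4L^2$. Since $|P-Q|\le3L$ in a cell, we obtain
\[
c(O/L)^2L^{-\a}\le C(O/L)^2O^{-\a}.
\]
Thus $\Theta\le C$, and (T1) follows from \eqref{eq:length}.

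\emph{Step 2: a single sheet.} Let $P_0=(t_0,r_0)\in\g$. For $P\in\g$, let $\bar\nu(P,s)$ be the mean of $\nu$ over $\g\cap B_s(P)$. This set has length at least $s$. Suppose that $P,Q\in\g\cap B_{r_0/16}(P_0)$, $|P-Q|\le s$ and $s/2\le\tilde s\le s\le r_0/16$. Then Lemma \ref{lem:energy}, applied with radius $r_0/8$, gives
\[
|\bar\nu(P,s)-\bar\nu(Q,\tilde s)|^2\le Cs^{-2}s^{2+\a}r_0^{-\a}.
\]
Summing over dyadic radii, we find
\[
|\nu(P)-\nu(P_0)|\le C\big(|P-P_0|/r_0\big)^{\a/2}\qquad\text{for all }P\in\g\cap B_{r_0/16}(P_0).
\]
So all outer normals in a disc $B_{cr_0}(P_0)$ are close to $\nu(P_0)$. Within this disc, a line in the direction $\nu(P_0)$ can only leave the region below $\g$, so it meets $\g$ at most once. Hence $\g$ is a single graph of small slope in a square of side comparable to $r_0$.

\emph{Step 3: $M\le C$, and higher derivatives.} By Step 2 at $(0,M)$, the set $E_u$ contains a ball of radius $cM$. Enlarge this ball until it touches $\partial E_u$. At the contact point, $b\le H_{E_u}\le CM^{-\a}$. Thus $M\le C$.

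Now dilate by $1/r_0$. Near the image of $(t_0,r_0e)$, the boundary is a Lipschitz graph of universal size, with curvature $r_0^\a f_\e(r_0|z|)$. Since $\e/2<r_0\le C$, all derivatives of this function are universally bounded there. So (R) gives (T2).

\emph{Step 4: $L\ge c$.} Suppose that $L$ is small. Since $M\ge1$, Step 1 gives $m\ge1/2$, and so $H(u)=b$. Let $Z_R$ denote the cylinder of radius $R$. Comparing with $Z_M$ at $X_0=(0,Me)$ and with $Z_m$ at $X_1=(L,me)$, we get
\[
b(m^{-\a}-M^{-\a})=2\int_{Z_M\setminus E_u}\frac{dY}{|X_0-Y|^{N+\a}}+2\int_{E_u\setminus Z_m}\frac{dY}{|X_1-Y|^{N+\a}} .
\]
The set $\{0<t<L,\ m<|z|<M,\ |z/|z|-e|<L\}$ has measure at least $cOL^{N-1}$. It lies within distance $CL$ of $X_0$ and $X_1$, and each of its points belongs to one of the two domains of integration. Hence $CO\ge cOL^{-1-\a}$, and $L\ge c$.
\end{proof}

\subsection{Compactness and exclusion of long necks}

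\begin{lemma}\label{lem:limit}
Let $u_j\ge0$ be continuous, even, $2L_j$-periodic and nonincreasing on $[0,L_j]$, with $1\le u_j(0)\le C$. Suppose that the sets $E_{u_j}$ are uniformly tame and have curvature $f_{\e_j}(|z|)$ off the axis. Suppose also that $\e_j\to\e$ and $L_j\to L\in(0,\infty]$.

Then a subsequence of $(u_j)$ converges locally uniformly to a continuous function $u$, and smoothly on $\{u>0\}$. The set $E_u$ is tame and has curvature $f_\e(|z|)$ off the axis.
\end{lemma}

\begin{proof}
Along a subsequence, the sets converge to a tame set with curvature $f_\e(|z|)$, and the graphs over $[0,L_j]$ converge locally in the Hausdorff sense to a monotone arc. The limit profile $\g$ has $\nu_2\ge0$, and by symmetry $\nu_2=1$ at its top point.

Suppose that $\nu_2(P)=0$ for some $P\in\g$. Then $\nu_1(P)=\pm1$, and \eqref{eq:J} gives
\[
0<2\int_\g\nu_2(Q)K_1\,d\mu(Q)=f_\e'(r)\le0,
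\]
a contradiction. So $\nu_2>0$ on $\g$. The monotone arc therefore has no vertical segment and is the graph of a continuous function. The claims follow.
\end{proof}

\begin{lemma}\label{lem:long}
For each $\delta>0$ there is $T_\delta$ with the following property. If $\e\le\delta/2$, $(L,u)\in\cC_\e$ and $T_\delta\le t\le L$, then $u(t)\le\delta$.
\end{lemma}

\begin{proof}
Otherwise there are $(L_j,u_j)\in\cC_{\e_j}$ with $\e_j\le\delta/2$, and points $t_j\le L_j$ with $t_j\to\infty$ and $u_j(t_j)>\delta$. The $u_j$ are monotone and uniformly bounded. So we can choose $s_j\in[t_j/3,2t_j/3]$ such that the oscillation of $u_j$ on $[s_j-\sqrt{t_j},s_j+\sqrt{t_j}]$ tends to zero. By tameness, a subsequence of $u_j(s_j+\cdot)$ converges locally smoothly to a constant $R\ge\delta$.

Since $\Lambda(0)<0$, Lemma \ref{lem:cyl} provides $\varphi\in C_c^\infty(\R)$ with $\int\varphi\,DH(R)\varphi<0$; a sufficiently dilated bump function will do. Let $\varphi_j$ be the odd $2L_j$-periodic function equal to $\varphi(\cdot-s_j)$ on $[0,L_j]$. On its support we have $f'_{\e_j}(u_j)=0$. By \eqref{eq:DH} and Lemma \ref{lem:kernel}(ii), the quadratic form at $(L_j,u_j)$ satisfies
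\[
\cQ(\varphi_j)\to2R^{N-2}\int\varphi\,DH(R)\varphi<0 .
\]
This contradicts $\mu_1=0$.
\end{proof}

\section{Proof of the main results}\label{s:5}

Let $\cZ\subset\R\times C([0,1])$ be the set of all limits of sequences $(L_j,u_j)\in\cC_{\e_j}$ with $\e_j\to0$. We allow $\e_j=0$, so $\cC_0\subset\cZ$. By Proposition \ref{prop:tame} and Lemma \ref{lem:limit}, the elements of $\cZ$ are solutions, they are uniformly tame, and they satisfy $L\ge c$ and $1\le u(0)\le C$. The set $\cZ$ is closed, and its subsets $\{L\le L_1\}$ are compact. The conclusion of Lemma \ref{lem:long} holds on $\cZ$ for every $\delta>0$.

\begin{lemma}\label{lem:slope}
For each $\theta>0$ there is $\delta_\theta\in(0,1/4]$ with the following property. If $(L,u)\in\cZ$, $t\in[0,L)$, $0<u(t)\le\delta_\theta$ and $L-t\ge\theta u(t)$, then $u'(t)\le-\delta_\theta$.
\end{lemma}

\begin{proof}
Otherwise there are $(L_j,u_j)\in\cZ$ and points $t_j$ such that
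\[
r_j:=u_j(t_j)\to0,\qquad u_j'(t_j)\to0,\qquad (L_j-t_j)/r_j\to\sigma\in[\theta,\infty].
\]
By (T2) at $(0,u_j(0))$, we have $t_j\ge c$. A subsequence of $(E_{u_j}-(t_j,0))/r_j$ converges to a tame set $E$ with zero curvature off the axis. Its profile $\g$ passes through $P=(0,1)$ with normal $(0,1)$, and $\nu_1\ge0$ on $\g\cap\{t<\sigma\}$. If $\sigma<\infty$, then $\g$ is symmetric about $\{t=\sigma\}$.

At $P$, formula \eqref{eq:J} reads $\int_\g\nu_1(Q)K_0\,d\mu(Q)=0$. If $\sigma=\infty$, the integrand is nonnegative. If $\sigma<\infty$, we pair each $Q\in\g\cap\{t<\sigma\}$ with its mirror image $Q^*$ and use $K_0(P,Q)>K_0(P,Q^*)$. In both cases $\nu_1\equiv0$. Since also $\nu_2\ge0$, the set $E$ is the unit cylinder. But this has curvature $b\ne0$.
\end{proof}

\begin{proposition}\label{prop:types}
Every element of $\cZ$ is of one of the types {\rm(I)--(III)}. Types {\rm(I)} and {\rm(II)} are relatively open in $\cZ$. There is $T_0$ such that $u=0$ on $[T_0,L]$ whenever $(L,u)\in\cZ$ and $L>T_0+1$.
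\end{proposition}

\begin{proof}
If $u(L)>0$, the solution is of type (I), and this condition is open. So assume that $u(L)=0$, and let $T\le L$ be the first positive zero of $u$.

\emph{The case $T<L$.} By Lemma \ref{lem:slope} with $\theta=1$, we have $u'\le-\delta_1$ just to the left of $T$. Near $(T,0)$, the set $E_u$ is therefore the subgraph $\{t<\phi(z)\}$ of a Lipschitz function $\phi$, which is smooth for $z\ne0$. The weak form of \eqref{eq:main} holds for test functions vanishing near $z=0$.

Let $\eta_s$ be a standard cutoff function at scale $s$ around $z=0$. For any test function $\varphi$,
\[
[\eta_s\varphi]_{W^{\a,1}(\R^{N-1})}\le Cs^{N-1-\a}\to0\qquad\text{as }s\to0 .
\]
The functional \eqref{eq:weak} is bounded by this seminorm. So the weak equation holds across $z=0$, and $\phi$ is smooth by (R). The solution is of type (II).

To see that type (II) is open, let $(L_j,u_j)\to(L,u)$ in $\cZ$ and fix $T<t_1<t_2<L$. Then $u_j(t_1)\to0$. For large $j$, Lemma \ref{lem:slope} gives $u_j'\le-\delta_1$ at all points of $[t_1,t_2]$ where $u_j>0$. Hence $u_j(t_2)=0$.

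\emph{The case $T=L$.} We claim that $L-t\ge\theta u(t)$ on $[0,L)$, with $\theta=c_0/2$. Otherwise, the point $P=(t,u(t))$ and its mirror image in $\{t=L\}$ both lie in the square of (T2) at $P$. They are then joined by an arc of the profile inside $\Pi$, which contradicts $u(L)=0$. Together with Lemma \ref{lem:slope}, the claim gives
\begin{equation}\label{eq:linear}
\delta_\theta(L-t)\le u(t)\le\theta^{-1}(L-t)\qquad\text{for $t<L$ close to $L$.}
\end{equation}

Next we check the hypothesis of (M) at $X_0=(L,0)$. By (T1), the classical perimeter of $E_u$ in $B_{2s}(X_0)$ is at most $Cs^{N-1}$. Hence its $\a$-perimeter in $B_s(X_0)$ is at most $Cs^{N-\a}$. The first variation identity holds for fields supported away from the vertices. For a field supported in $B_s(X_0)$ with Lipschitz constant $C/s$, the first variation is bounded by $C/s$ times the $\a$-perimeter in that ball. Both sides of the identity are thus $O(s^{N-1-\a})$. A cutoff argument shows that it holds for all fields supported near $X_0$.

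By tameness, every sequence of blow-ups at $X_0$ has a subsequence which converges, smoothly off the axis. By (M) the limit is a cone. By symmetry and \eqref{eq:linear}, it equals $\{|z|<\kappa|t|\}$ for some $\kappa\in(0,\infty)$. Its curvature vanishes, so $\kappa=\kappa_*$. The limit is therefore independent of the sequence, and smooth convergence gives $u'(t)\to-\kappa_*$ as $t\to L^-$. The solution is conical.

\emph{Large periods.} Put $T_0:=T_{\delta_1}+1$ and suppose that $L>T_0+1$. On $[T_0-1,T_0]$ we have $u\le\delta_1$ by Lemma \ref{lem:long}, and $u'\le-\delta_1$ wherever $u>0$ by Lemma \ref{lem:slope}. Hence $u(T_0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}]
Let $\cC:=\cC_0$. It contains the local branch, normalized by $u(0)\ge u(L)$, by the local uniqueness in (B). Propositions \ref{prop:branch} and \ref{prop:tame} give pathwise connectedness and all of (i) except the upper bound on $L$. That bound follows from Proposition \ref{prop:types}, since $\cC\subset\cZ$ and $u>0$ on $\cC$.

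If $\min u$ had a positive lower bound on $\cC$, then Lemma \ref{lem:limit} would show that $\cC$ is compact in $V$. This is false. So $\min u$ has infimum $0$ on the connected set $\cC$, and it equals $1$ at $p_*$. This proves (ii).

A sequence as in (iii) has a subsequence converging to some $(L,u)\in\cZ$ with $u(L)=0$. The limit is not of type (II), because that type is open and the members of the sequence are of type (I). By Proposition \ref{prop:types}, it is conical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
For $\e>0$ we have $\min u>\e/2$ on $\cC_\e$. By Proposition \ref{prop:tame} and Lemma \ref{lem:limit}, the sets $\cC_\e\cap\{L\le L_1\}$ are compact in $V$. Since $\cC_\e$ is not compact, $L$ is unbounded on $\cC_\e$.

Let $\cD$ be the connected component of $p_*$ in $\cZ$. It is closed and contains $\cC$. Suppose that $L$ is bounded on $\cD$. Then $\cD$ is a compact component of the locally compact space $\cZ$. By the separation lemma \cite[Chapter I]{Wh}, it is contained in a compact, relatively open subset of $\cZ$. Hence there is a bounded open set $U\subset\R\times C([0,1])$ with
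\[
p_*\in U,\qquad\partial U\cap\cZ=\emptyset .
\]
For $\e>0$, the set $\cC_\e$ is connected, contains $p_*$ and is unbounded. So it meets $\partial U$. Letting $\e\to0$ and using Lemma \ref{lem:limit}, we find a point of $\partial U\cap\cZ$, a contradiction. Thus $L$ is unbounded on $\cD$.

By Proposition \ref{prop:types}, all elements of $\cD$ with $L$ large are of type (II). Types (I) and (II) are therefore nonempty, disjoint, relatively open subsets of the connected set $\cD$. So type (III) occurs as well.

Finally, let $(L_j,u_j)\in\cD$ with $L_j\to\infty$. By Lemma \ref{lem:limit}, a subsequence of $(u_j)$ converges locally uniformly to an even function $u$. We have $u(0)\ge1$ and $u=0$ outside $[-T_0,T_0]$, and $E_u$ satisfies \eqref{eq:main} off the axis. By Lemma \ref{lem:slope}, $u'(t)\le-\delta_1$ whenever $t>0$ and $0<u(t)<\delta_1$. The argument for the case $T<L$ in Proposition \ref{prop:types} then shows that $E_u$ is smooth at its two poles.

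By (A), $E_u$ is a ball. It is centered at the origin and has curvature $b$, so its radius is $R_*$. The limit does not depend on the subsequence. Since $u_j=0$ on $[T_0,L_j]$, the convergence is uniform on $[0,L_j]$.
\end{proof}

\end{document}
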